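# Double transitivity, infinite transitivity and a Tits alternative for connected automorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected, possibly infinite-dimensional, group of automorphisms of an algebraic variety in characteristic zero. We prove that if $G$ is 2-transitive, then it is infinitely transitive, unless it is a classical affine or projective group. We deduce the finite generation conjecture of Arzhantsev, Kuyumzhiyan and Zaidenberg, with the optimal number of generators: on every generically flexible affine variety of dimension at least two, two $\mathbb G_a$-subgroups generate a group that is infinitely transitive on its open orbit. We also prove that every connected automorphism group is solvable or contains a non-abelian free group. Conjectures of Arzhantsev–Zaidenberg and of Andrist–Arzhantsev follow.

## 1. Introduction

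Throughout, $k$ is an algebraically closed field of characteristic zero, varieties are irreducible, and $X$ is a variety of dimension $n\ge1$. An action on $X$ is *$m$-transitive* if it is transitive on the variety $\operatorname{Conf}_m(X)$ of $m$-tuples of distinct points. It is *infinitely transitive* if this holds for all $m$.

A *family* is a collection $(g_t)_{t\in P}$ of automorphisms, indexed by a smooth variety $P$, such that $(t,x)\mapsto g_tx$ is a morphism. It is *based* if a point $o\in P$ with $g_o=\mathrm{id}$ is given. A subgroup $G\subset\operatorname{Aut}(X)$ is *connected* if it is a union of based families. By resolution of singularities, this is Ramanujam's notion [R].

Every group generated by connected algebraic subgroups is connected. An example is the group $\operatorname{SAut}(X)$ generated by all $\mathbb G_a$-subgroups. An affine variety is *generically flexible* if $\operatorname{SAut}(X)$ has an open orbit.

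### Previous results

**Multiple transitivity.** Knop [Kn] classified the 2-transitive actions of algebraic groups. Arzhantsev, Flenner, Kaliman, Kutzschebauch and Zaidenberg proved that, for affine $X$ with $n\ge2$, the group $\operatorname{SAut}(X)$ is infinitely transitive on its open orbit if it has one [AFKKZ, Theorem 2.2]. Arzhantsev [A] showed that 2-transitivity of the full group $\operatorname{Aut}(X)$ implies infinite transitivity when $X$ is quasi-affine, $n\ge 2$, and $X$ has a nontrivial $\mathbb G_a$- or $\mathbb G_m$-action. The last two results use the subgroups $\exp(kf\partial)$ for all $f\in\ker\partial$, where $\partial$ is a locally nilpotent derivation (LND). A smaller group need not contain these subgroups.

**Finite generation.** Arzhantsev, Kuyumzhiyan and Zaidenberg conjectured that, on every generically flexible affine variety with $n\ge 2$, finitely many $\mathbb G_a$-subgroups generate a group that is infinitely transitive on its open orbit [AKZ, Conjecture 1.1]. They showed that countably many suffice. They proved the conjecture for toric varieties smooth in codimension two, and showed that three subgroups suffice on $\mathbb A^n$.

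Andrist and Arzhantsev [AA] study pairs of subgroups on the plane and recall further examples, such as Danielewski surfaces. They ask for Lie-algebraic criteria for infinite and generic infinite transitivity, with algebraic proofs, and conjecture a sufficient condition.

**Free subgroups.** Arzhantsev and Zaidenberg proved that a group generated by finitely many $\mathbb G_a$-subgroups is unipotent or contains the free group $F_2$, in the case of root subgroups on affine toric varieties [AZ1] and in the case of affine surfaces [AZ2]. On surfaces, the Tits alternative for arbitrary groups of automorphisms is due to Lamy, Cantat and Urech; see the survey in [AZ1]. For general affine varieties, the existence of a free subgroup was a conjecture even under the assumption of 2-transitivity [AZ1, Conjecture 1].

### New results

**Theorem A.** *Let $G\subset\operatorname{Aut}(X)$ be connected and 2-transitive. Then one of the following holds.*

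1. *$G$ is infinitely transitive.*
2. *$X\cong\mathbb P^n$ and $G=\mathrm{PGL}_{n+1}$.*
3. *$X\cong\mathbb A^n$ and $G=G_0\ltimes k^n$, where $G_0\subset\mathrm{GL}_n$ is a closed subgroup transitive on $k^n\setminus\{0\}$.*

*In particular, for $n\ge2$, 3-transitivity implies infinite transitivity.*

This determines all finite values $\ge 2$ of the transitivity degree studied in [ASZ].

**Corollary A′.** *Let $k$ be uncountable. If $\operatorname{Aut}(X)$ is 2-transitive, then it is infinitely transitive, or $X\cong\mathbb A^1$, or $X\cong\mathbb P^n$.*

Theorem A comes from a statement about vector fields that needs no integrability assumption.

**Theorem B.** *Let $X$ be smooth and let $L$ be an infinite-dimensional Lie algebra of regular vector fields on $X$. Suppose that the evaluation map $L\to T_xX\oplus T_yX$ is surjective for all $x\ne y$. Then $L\to\bigoplus_{x\in S}T_xX$ is surjective for every finite set $S\subset X$.*

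The next theorem proves the conjecture of [AKZ] with two subgroups, whose conjugacy classes can be prescribed.

**Theorem C.** *Let $X$ be affine with $n\ge2$, and suppose that $\operatorname{SAut}(X)$ has an open orbit $O$. Let $H_1,H_2$ be any two $\mathbb G_a$-subgroups, possibly equal.*

1. *There is $g\in\operatorname{SAut}(X)$ such that the fixed set $O^G$ of $G=\langle H_1,gH_2g^{-1}\rangle$ has codimension at least two and $G$ is infinitely transitive on $O\setminus O^G$.*
2. *$H_1$ and $n$ suitable conjugates of $H_2$ generate a group that is infinitely transitive on all of $O$.*

For example, for every $n\ge2$, two conjugates of a one-parameter translation group generate a group that is infinitely transitive on $\mathbb A^n$.

Say that a group *involves* $\mathrm{PGL}_2(k)$ if one of its subgroups surjects onto $\mathrm{PGL}_2(k)$. Such a group contains $F_2$.

**Theorem D.** *Every connected subgroup of $\operatorname{Aut}(X)$ is solvable or involves $\mathrm{PGL}_2(k)$. In particular, it is solvable or contains $F_2$.*

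This is an alternative for connected groups. We make no claim about arbitrary finitely generated subgroups of $\operatorname{Aut}(X)$.

**Corollary D′.** *Let $X$ be quasi-affine and let $G$ be generated by finitely many connected algebraic subgroups. Then $G$ is a solvable linear algebraic group or contains $F_2$. If the generating subgroups are unipotent, then $G$ is a unipotent algebraic group or contains $F_2$. In particular, [AZ1, Conjecture 1] holds.*

Finally we give the criteria requested in [AA]. Part 2 below is the conjecture at the end of [AA, Section 3]. The Lie algebra $L(G)$ is defined in Section 2.

**Theorem E.**

1. *Let $G$ be generated by connected algebraic subgroups $H_i$ and have an open orbit $\Omega$. Let $\mathfrak l$ be the Lie algebra generated by the $\operatorname{Lie}H_i$. Then $G$ is infinitely transitive on $\Omega$ if and only if $\dim\mathfrak l=\infty$ and $\mathfrak l\to T_xX\oplus T_yX$ is surjective for all distinct $x,y\in\Omega$.*
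2. *These conditions hold if $X$ is affine, $n\ge2$, the $H_i$ are $\mathbb G_a$-subgroups, and $\mathfrak l$ has finite codimension in the Lie algebra $N(X)$ generated by all LNDs.*
3. *For any connected $G\subset\operatorname{Aut}(X)$ the following are equivalent:*
   - *(a) $G$ has an open orbit on $X^m$ for every $m$;*
   - *(b) $G$ has an open orbit on $X^{n+3}$;*
   - *(c) every subspace of finite codimension in $L(G)$ spans the tangent space at a general point.*

The exponent $n+3$ is optimal, as $\mathrm{PGL}_{n+1}$ shows.

## 2. Families and vector fields

The material of this section is essentially standard; compare [R], [AFKKZ, Section 1] and [KZ]. We include proofs of the forms we need.

The inverses of the members of a family form a family [R]. The *product* of based families $(g_s)$ and $(h_t)$ is the based family $(g_sh_t)_{(s,t)}$, and their commutator is defined likewise. Hence the derived subgroup $G'$ of a connected group $G$ is connected.

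A *$G$-variety* is a variety $Y$ with an action of $G$ such that every family in $G$ acts as a family. A based family and a vector $\tau\in T_oP$ define a vector field on $Y$, by differentiating $t\mapsto g_ty$ along $\tau$. We call it a *velocity* of the family.

**Lemma 2.1.** *Let $\mathcal C$ be a collection of based families in $G$ that is closed under products and covers $G$. Let $y$ be a point of a $G$-variety. Then $Gy$ is a smooth locally closed subvariety. For some $(g_t)\in\mathcal C$ and some $t_1$, the values at $y$ of the velocities of $(g_{t_1}^{-1}g_t)$, based at $t_1$, fill $T_y(Gy)$.*

*Proof.* Choose $(g_t)\in\mathcal C$ for which the closure $Z$ of $\{g_ty\}$ has maximal dimension. Multiplying the family by another member of $\mathcal C$ gives an irreducible closed set containing $Z$, hence equal to $Z$. Thus $Z=\overline{Gy}$. The orbit contains a dense open subset of $Z$, so by homogeneity it is open in $Z$ and smooth. By generic smoothness, $t\mapsto g_ty$ is a submersion to $Gy$ at some $t_1$. ∎

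Now let $X$ be smooth; for singular $X$ we work on the smooth locus. If $V$ is a subspace of the Lie algebra $\operatorname{Vec}(X)$ of regular vector fields, write $V_x$ for the fields in $V$ that vanish at $x$. For $z=(x_1,\dots,x_m)$, write $V(z)$ for the image of $V$ in $\bigoplus T_{x_i}X$.

For connected $G$, let $L=L(G)\subset\operatorname{Vec}(X)$ be the set of all velocities of based families in $G$. Taking products and conjugates shows that $L$ is a $G$-stable vector space.

Let $V\subset \operatorname{Vec}(X)$ be any $G$-stable subspace and let $w\in V$. For a family in $G$ with affine parameter space $P$, the map $t\mapsto(g_t^{-1})_*w$ is an element of $k[P]\otimes\operatorname{Vec}(X)$ with all its values in $V$. So it lies in $k[P]\otimes V$. For a based family, its derivative along $\tau$ is $[v,w]$, where $v$ is the corresponding velocity. Hence $[L,V]\subset V$. In particular, $L$ is a Lie algebra and its $G$-stable subspaces are ideals.

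Lemma 2.1 gives
$$T_z(Gz)=L(z)\qquad(z\in X^m).\tag{1}$$
Since $\operatorname{Conf}_m(X)$ is irreducible, it contains at most one open orbit. Therefore
$$G\text{ is $m$-transitive}\iff L(z)=T_zX^m\text{ for all }z\in\operatorname{Conf}_m(X).\tag{2}$$

**Remark 2.2.** Suppose that $G$ is generated by connected algebraic subgroups $H_i$, and let $\mathfrak l\subset L$ be generated by the $\operatorname{Lie}H_i$. Lemma 2.1, applied to products of the $H_i$, shows that $T_z(Gz)$ is spanned by the values of the $G$-translates of the $\operatorname{Lie}H_i$. The space $\operatorname{Vec}(X)$ is a union of finite-dimensional rational $H_i$-modules, and $\mathfrak l$ is stable under $\operatorname{Lie}H_i$. So $\mathfrak l$ is stable under each $H_i$ and contains these translates. Thus (1) and (2) also hold with $\mathfrak l$ in place of $L$.

We will use Seidenberg's theorem [S]: in characteristic zero, a derivation that preserves an ideal preserves its radical. Geometrically, the vector field is tangent to the reduced zero set of the ideal.

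**Lemma 2.3.** *Let $\mathcal E$ be a coherent subsheaf of the tangent sheaf $\mathcal T_X$, and let $\mathcal E(x)\subset T_xX$ be its space of values at $x$. A vector field $v$ with $[v,\mathcal E]\subset\mathcal E$ is tangent to each closed set $Z_j=\{x:\dim\mathcal E(x)<j\}$. If such fields span the tangent space at every point of an open set $U$, then $\dim\mathcal E(x)$ is constant on $U$.*

*Proof.* In a local frame, $Z_j$ is defined by the coefficients of all $w_1\wedge\dots\wedge w_j$ with $w_i\in\mathcal E$. By the Leibniz rule for the Lie derivative, $v$ preserves the ideal they generate. So $v$ is tangent to $Z_j$. A nonempty proper closed subset of $U$ has a point at which its tangent space is proper, which gives the last assertion. ∎

## 3. Proof of Theorem B

We use the filtration by order of vanishing, as in the theory of transitive Lie algebras of Cartan and Guillemin–Sternberg [GS]. No classification is needed.

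For a finite set $S$ and $r\ge1$, let $L(S,r)$ consist of the fields in $L$ that vanish to order at least $r$ at every point of $S$. It has finite codimension in $L$, so it is nonzero. Moreover,
$$[L,L(S,r+1)]\subset L(S,r).\tag{3}$$
The hypothesis says that $L(x)=T_xX$ and $L_x(y)=T_yX$ for all $y\ne x$.

**Step 1. Each $L_x$ is a maximal subalgebra of $L$.**

Let $L_x\subset\mathfrak m\subsetneq L$ be a subalgebra. Then $\mathfrak m(x)\ne T_xX$, whereas $\mathfrak m(y)=T_yX$ for $y\neq x$. By Lemma 2.3 for the sheaf $\mathcal O_X\mathfrak m$, every field in $\mathfrak m$ is tangent to the point $\{x\}$. Hence $\mathfrak m=L_x$.

**Step 2. For all $r$ and all $y\ne x$, the space $L(\{x\},r)$ spans $T_yX$.**

Put $K=k(X)$. The nonzero $K$-subspaces $K\cdot L(\{x\},r)$ of $\operatorname{Der}_kK$ decrease with $r$. They therefore stabilize at some $E\ne0$. By (3), $[L,E]\subset E$. Since $E$ is spanned by elements of $L$, it follows that $[E,E]\subset E$.

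Let $\mathcal E=E\cap\mathcal T_X$. By Lemma 2.3, its space of values has dimension $\dim_KE$ at every point. Consider
$$\mathfrak m=\{v\in L:v(x)\in\mathcal E(x)\}.$$
For $v,w\in\mathfrak m$, choose local sections $a,b$ of $\mathcal E$ such that $v-a$ and $w-b$ vanish at $x$. Then
$$[v,w]=[v-a,w-b]+[v,b]+[a,w]-[a,b].$$
The first term vanishes at $x$, and the others are sections of $\mathcal E$. So $\mathfrak m$ is a subalgebra. It strictly contains $L_x$, so $\mathfrak m=L$ by Step 1. Hence $E=\operatorname{Der}_kK$.

Thus each $L(\{x\},r)$ spans the tangent space at a general point. It is normalized by $L_x$, which spans all tangent spaces on $X\setminus\{x\}$. Lemma 2.3 now gives the claim.

**Step 3. Ideals in the formal completion.**

Fix $y\in X$. Let $W$ be the Lie algebra of formal vector fields at $y$, and let $W_j$ consist of those vanishing to order at least $j$. We have $L\subset W$. For a subspace $V\subset W$, let $\overline V=\bigcap_j(V+W_j)$ be its closure. The bracket is continuous, so $\mathfrak g=\overline L$ is a Lie algebra. Call $V$ *transitive* if $V(y)=T_yX$.

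Suppose that $w\in W$ has order exactly $j\ge1$. The term of degree $j-1$ in $[v,w]$ is the derivative of the leading term of $w$ in the direction $v(y)$. Since the characteristic is zero, we obtain:

$(*)$ *If $V$ is transitive and $w$ has order exactly $j\ge1$, then $[v,w]$ has order exactly $j-1$ for some $v\in V$.*

This has two consequences.

(a) *Every nonzero ideal $I$ of $\mathfrak g$ is transitive.* Repeated use of $(*)$ gives $I(y)\ne0$. Then
$$\{v\in L:v(y)\in I(y)\}=L\cap\bigl(I+(\mathfrak g\cap W_1)\bigr)$$
is a subalgebra strictly containing $L_y$. By Step 1 it equals $L$.

(b) *If $I,J$ are nonzero ideals of $\mathfrak g$, then $[I,J]\ne0$.* By $(*)$, evaluation at $y$ is injective on the centralizer of a transitive subspace. So this centralizer has dimension at most $n$. If $[I,J]=0$, then (a) shows that $\dim I\le n$ and that the kernel of $\operatorname{ad}:\mathfrak g\to\operatorname{End}(I)$ has dimension at most $n$. Thus $\dim\mathfrak g\le n^2+n$, contrary to $\dim L=\infty$.

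**Step 4. Conclusion.**

For a nonempty finite set $S\subset X\setminus\{y\}$, put
$$J_S=\bigcap_r\overline{L(S,r)}\subset\mathfrak g .$$
By (3) and continuity, $J_S$ is an ideal of $\mathfrak g$. Also (3) gives $[L(S,r+1),L(S',r+1)]\subset L(S\cup S',r)$, whence
$$[J_S,J_{S'}]\subset J_{S\cup S'}.\tag{4}$$

We claim that $J_{\{x\}}\ne0$ for $x\ne y$. Fix $0\ne\tau\in T_yX$. By Step 2, the sets
$$A_r=\{w\in\overline{L(\{x\},r)}:w(y)=\tau\}$$
form a decreasing sequence of nonempty closed affine subspaces of $W$. Their images in each finite-dimensional space $W/W_j$ stabilize, and the stable images form a surjective inverse system. An element of its limit lies in every $A_r$, because $A_r$ is closed. This proves the claim.

By (4), (b) and induction on $|S|$, every $J_S$ is nonzero. By (a) it is transitive. A subspace and its closure have the same values at $y$, so $L(S,1)$ spans $T_yX$. This holds for all $S$ and all $y\notin S$, which proves Theorem B. ∎

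## 4. Doubly transitive groups

We use two classical theorems.

- **Ramanujam [R].** A connected subgroup of $\operatorname{Aut}(X)$ in which injectively parametrized families have bounded dimension is an algebraic group acting algebraically.
- **Knop [Kn].** A faithful 2-transitive action of an algebraic group on a variety of positive dimension is as in case 2 or case 3 of Theorem A.

*Proof of Theorem A.* The variety $X$ is homogeneous, hence smooth. If $\dim L(G)=\infty$, then (2) and Theorem B show that $G$ is infinitely transitive.

Suppose that $\dim L(G)<\infty$, and let $(g_t)_{t\in P}$ be an injectively parametrized family in $G$. The closed sets $\{(s,t):g_sx=g_tx\}$, for $x\in X$, intersect in the diagonal of $P\times P$. Finitely many of them already do so. Hence $t\mapsto g_tz$ is injective for some $m$ and some $z\in X^m$. By (1), $\dim P\le\dim Gz\le\dim L(G)$. The theorems of Ramanujam and Knop now apply.

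For $n\ge2$, the groups in cases 2 and 3 preserve collinearity, so they are not 3-transitive. ∎

Theorem E(1) follows at once from Theorem B on $\Omega$, together with (2) and Remark 2.2.

*Proof of Corollary A′.* Let $G$ be the union of all based families in $\operatorname{Aut}(X)$. It is a connected normal subgroup. We first show that it has countable index.

The variety $X$ has a model $X_0$ over a countable algebraically closed subfield $k_0$. Every automorphism of $X$ comes from an automorphism of $X_0\times\operatorname{Spec}R$ over $R$, for some smooth finitely generated $k_0$-subalgebra $R\subset k$. Up to isomorphism there are only countably many such pairs of an algebra and an automorphism. Each pair defines a family indexed by the smooth variety $\operatorname{Spec}(R\otimes_{k_0}k)$, and each family lies in one coset of $G$. This proves the claim.

Consequently $G$ has countably many orbits on $\operatorname{Conf}_2(X)$. Since $k$ is uncountable, one of them is dense, hence open. They are permuted transitively by $\operatorname{Aut}(X)$, so all are open and there is only one. Now apply Theorem A to $G$, and recall that $\operatorname{Aut}(\mathbb A^n)$ is infinitely transitive for $n\ge2$. ∎

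## 5. Groups generated by additive subgroups

### 5.1. General translates

The following version of Kleiman's transversality theorem is close to [AFKKZ, Theorem 1.15].

**Lemma 5.1.** *Let a connected group $\Sigma$ act transitively on finitely many $\Sigma$-varieties $Y_i$, and let $A_i,B_i\subset Y_i$ be constructible. Then some $g\in\Sigma$ satisfies*
$$\dim(gA_i\cap B_i)\le\dim A_i+\dim B_i-\dim Y_i\quad\text{for all }i.$$
*If the right side is negative, the intersection is empty.*

*Proof.* By Lemma 2.1, for each $y\in Y_i$ there is a based family such that $t\mapsto g_ty$ is submersive at $o$. The same family works on a neighbourhood of $y$. A finite product of such families gives one family $(g_t)_{t\in P}$ that works for all $i$ and all $y$.

Consider its $N$-fold product, indexed by $P^N$. Suppose that $(t_1,\dots,t_N)\mapsto g_{t_1}\cdots g_{t_N}y$ is not submersive at some point. Then each $t_j$ lies in a proper closed subset of $P$ determined by $y,t_{j+1},\dots,t_N$. So for fixed $y$, the bad parameters have codimension at least $N$.

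Take $N>\max\dim Y_i$. Then the bad locus in $P^N\times Y_i$ does not dominate $P^N$. Hence there is a dense open $U\subset P^N$ such that all the orbit maps $U\to Y_i$, $u\mapsto g_uy$, are smooth. The set $\{(u,a)\in U\times A_i:g_ua\in B_i\}$ therefore has dimension at most $\dim U+\dim A_i+\dim B_i-\dim Y_i$. Take $g=g_u$ for general $u$. ∎

For the rest of this section, $X$ is affine, $n\ge2$, and $\Sigma=\operatorname{SAut}(X)$ has an open orbit $O$. By [AFKKZ, Theorem 2.2], $\Sigma$ is infinitely transitive on $O$.

**Lemma 5.2.** *Let $S\subset O$ be finite and let $y\in O\setminus S$. There are LNDs $\partial_1,\dots,\partial_n$ such that:*

- *the vectors $\partial_i(y)$ form a basis of $T_yO$;*
- *$\{df(y):f\in\ker\partial_i\}$ is the annihilator of $\partial_i(y)$;*
- *some $f_i\in\ker\partial_i$ satisfies $df_i(y)\ne0$ and $f_i(y)\notin f_i(S)$.*

*Proof.* By Remark 2.2 there are $n$ LNDs that are independent at a general point. Their kernels have transcendence degree $n-1\ge1$. So the three conditions hold when the points of $S\cup\{y\}$ are general. By infinite transitivity and conjugation they can be met for any $S$ and $y$. ∎

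Let $V_m$ be the variety of $m$-tuples of nonzero tangent vectors at distinct points of $O$. It has dimension $2nm$.

**Lemma 5.3** (compare [AFKKZ, Section 4]). *The group $\Sigma$ is transitive on $V_m$.*

*Proof.* In the notation of Lemma 5.2, put $q=\prod_{x\in S}(f_i-f_i(x))^2$. Let $f\in\ker\partial_i$ vanish at $y$. The automorphism $\exp(qf\partial_i)$ fixes $S\cup\{y\}$ pointwise. Its differential is the identity at the points of $S$, and at $y$ it is
$$u\longmapsto u+q(y)\,df(u)\,\partial_i(y).$$
These transvections generate $\mathrm{SL}(T_yO)$, which is transitive on nonzero vectors. So we may first match the base points of two tuples and then match the vectors one at a time. ∎

### 5.2. Proof of Theorem C

Let $\xi,\eta$ be vector fields generating $H_1,H_2$, with zero sets $Z_1,Z_2\subsetneq O$. The group $H_i$ acts freely on $O\setminus Z_i$. Put
$$h_j=\exp(2^j\xi),\qquad j=1,\dots,9n+3 .$$
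For $g\in\Sigma$ write $H'=gH_2g^{-1}$, $\eta'=g_*\eta$ and $Z'=gZ_2$. We claim that $g$ can be chosen with the following four properties.

- (i) $\dim(Z_1\cap Z')\le n-2$.
- (ii) For each $x\in O\setminus Z_1$, at most $n$ of the points $h_jx$ lie in $Z'$.
- (iii) No nontrivial $H'$-orbit is contained in $Z_1$.
- (iv) Let $I$ be a set of $6n$ indices, and let $x_1,x_2,x_3\in O$. Suppose that the $18n$ points $h_jx_a$ $(j\in I,\ a=1,2,3)$ are distinct and lie outside $Z'$. Then the values of the fields $(h_j^{-1})_*\eta'$, $j\in I$, span $\bigoplus_aT_{x_a}O$.

Each property follows from finitely many conditions of the type in Lemma 5.1, so they can be imposed together. For (i), take $Y=O$, $A=Z_2$ and $B=Z_1$.

For (ii), take $Y=\operatorname{Conf}_{n+1}(O)$ and $A=Y\cap Z_2^{n+1}$. For each set $J$ of $n+1$ indices, take $B=\{(h_jx)_{j\in J}:x\in O\setminus Z_1\}$. Then $A$ has codimension at least $n+1$ and $\dim B\le n$. So we can arrange that $gA\cap B=\emptyset$.

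For (iii), fix distinct $u_0,\dots,u_n\in H_2$. The same count applies to $A=\{(u_0x,\dots,u_nx):x\in O\setminus Z_2\}$ and $B=Y\cap Z_1^{n+1}$.

For (iv), take $Y=V_{18n}$, which has dimension $36n^2$. Let $A\subset Y$ consist of the tuples of values of $\eta$, so that $\dim A=18n^2$. Let $B_I\subset Y$ consist of the tuples of the form
$$\bigl(dh_j(u_{j,a})\bigr)_{j\in I,\ a=1,2,3},\qquad u_{j,a}\in T_{x_a}O,\quad (x_1,x_2,x_3)\in O^3,$$
for which the $6n$ vectors $(u_{j,1},u_{j,2},u_{j,3})$ do not span $\bigoplus_aT_{x_a}O$. The $3n\times6n$ matrices of rank less than $3n$ have codimension $3n+1$. Hence
$$\dim B_I\le 3n+18n^2-(3n+1)=18n^2-1 .$$
So we can arrange that $gA\cap B_I=\emptyset$ for all $I$, and this gives (iv). The claim is proved.

Put $G=\langle H_1,H'\rangle$ and $\Omega=O\setminus(Z_1\cap Z')=O\setminus O^G$. Let $x_1,x_2,x_3\in O\setminus Z_1$ be distinct.

The differences $2^i-2^j$ with $i\ne j$ are pairwise distinct. So for each $a<b$, the equality $h_ix_a=h_jx_b$ holds for at most one pair $(i,j)$. After discarding at most three indices, all the points $h_jx_a$ are distinct. By (ii), after discarding at most $3n$ more, they all lie outside $Z'$. At least $6n$ indices remain.

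The fields $(h_j^{-1})_*\eta'$ belong to $L(G)$. By (iv) and (1), the $G$-orbit of $(x_1,x_2,x_3)$ is open in $O^3$. Thus all triples of distinct points of $O\setminus Z_1$ lie in one orbit.

By (iii), for each $x\in\Omega$ only finitely many $h\in H'$ send $x$ into $Z_1$. So every triple in $\Omega$ can be moved into $O\setminus Z_1$, and $G$ is 3-transitive on $\Omega$. By Theorem A it is infinitely transitive on $\Omega$. Together with (i), this proves part 1.

For part 2, put $g_1=g$. Use Lemma 5.1 to choose $g_2,\dots,g_n$ successively, each satisfying (iii), so that
$$\dim(Z_1\cap g_1Z_2\cap\dots\cap g_iZ_2)\le n-1-i .$$
The last intersection is empty. Hence every point of $Z_1$ is moved off $Z_1$ by some element of one of the groups $g_iH_2g_i^{-1}$. A general member of the product of these $n$ groups therefore moves any given finite subset of $O$ into $O\setminus Z_1\subset\Omega$. Part 2 now follows from part 1. ∎

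### 5.3. Proof of Theorem E(2)

Since $G\subset\operatorname{SAut}(X)$ has an open orbit $\Omega$, the variety $X$ is generically flexible and $\Omega\subset O$. Let $c$ be the codimension of $\mathfrak l$ in $N(X)$, and let $x\ne y$ be points of $\Omega$. Apply Lemma 5.2 with $S=\{x\}$, and normalize so that $f_i(x)=0$. Then $f_i(y)\ne0$.

The spaces $k[f_i]\partial_i$ lie in $N(X)$, so $\dim\mathfrak l=\infty$. Moreover, there are nonzero polynomials $p_i$ of degree at most $c$ such that
$$w_i=f_i^{\,nc+1}p_i(f_i)\,\partial_i\in\mathfrak l .$$
The $n$-vector $w_1\wedge\dots\wedge w_n$ vanishes at $y$ to order at most $nc$. Since $\mathfrak l(y)=T_yX$, applying at most $nc$ Lie derivatives along suitable elements of $\mathfrak l$ gives an $n$-vector that is nonzero at $y$.

Each $w_i$ vanishes at $x$ to order at least $nc+1$. So the new $n$-vector is a sum of wedge products of elements of $\mathfrak l_x$. Thus $\mathfrak l_x(y)=T_yX$. Together with $\mathfrak l(x)=T_xX$, this is the required surjectivity. ∎

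## 6. The Tits alternative

**Proposition 6.1.** *Let $G\subset\operatorname{Aut}(X)$ be connected and transitive, with $\dim X\ge1$. If $G$ does not involve $\mathrm{PGL}_2(k)$, then its second derived subgroup $G''$ is not transitive on $X$.*

*Proof.* Fix $x\in X$ and put $L=L(G)$. The subalgebra $L_x$ has codimension $n$, so it lies in a maximal proper subalgebra $\mathfrak m$. Put $Q=L/\mathfrak m$.

Consider the total space of the bundle $T^*X\otimes Q$. Its points are linear maps $y:T_pX\to Q$ with $p\in X$. The group $G$ acts on it by $gy=y\circ(dg)^{-1}$. Let $e$ be the point given by the projection $T_xX=L/L_x\to Q$, and let $Y=Ge$.

Each $w\in L$ defines a regular map
$$\lambda_w:Y\to Q,\qquad\lambda_w(y)=y(w(p)).$$
Let $\tilde v$ denote the natural lift of $v\in L$ to the bundle. It is tangent to $Y$, and $T_eY=\{\tilde v(e):v\in L\}$ by Lemma 2.1. From the definitions,
$$\lambda_w(gy)=\lambda_{(g^{-1})_*w}(y),\qquad\text{and hence}\qquad\tilde v\lambda_w=\lambda_{[v,w]}.\tag{5}$$
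Note that $\lambda_w(e)$ is the class of $w$ in $Q$.

**Step 1. The space $Q$ is one-dimensional.**

Let $M\subset G$ be the stabilizer of the subspace $\mathfrak m$, and let $\Gamma$ be its image in $\mathrm{GL}(Q)$. Let $Y_0\subset Y$ be the reduced common zero set of the $\lambda_w$ with $w\in\mathfrak m$. By (5), the kernel of $w\mapsto\lambda_w(ge)$ is $g_*\mathfrak m$. This subspace has the same finite codimension as $\mathfrak m$, so $Y_0=Me$.

Define a morphism
$$\rho:Y_0\to\operatorname{End}(Q),\qquad\rho(y)(w+\mathfrak m)=\lambda_w(y).$$
For $g\in M$, the endomorphism $\rho(ge)$ is the action of $g^{-1}$ on $Q$. So $\Gamma=\rho(Y_0)$ is constructible, and is therefore a closed subgroup of $\mathrm{GL}(Q)$.

Let $v\in\mathfrak m$. By (5), $\tilde v$ preserves the ideal generated by the coordinates of the $\lambda_w$, $w\in\mathfrak m$. By Seidenberg's theorem it is tangent to $Y_0$. Again by (5), $d\rho(\tilde v(e))$ is the action of $\operatorname{ad}v$ on $Q$. Thus $\mathfrak m$ acts on $Q$ through $\operatorname{Lie}\Gamma$.

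Since $\Gamma$ does not involve $\mathrm{PGL}_2(k)$, its identity component is solvable. By Lie's theorem, $\mathfrak m$ preserves a line in $Q$. The preimage of this line in $L$ is a subalgebra. By maximality of $\mathfrak m$, the line is all of $Q$. From now on we identify $Q$ with $k$.

**Step 2. A field of transcendence degree at most one.**

Let $F\subset k(Y)$ be generated over $k$ by the ratios $\lambda_w/\lambda_u$, where $u,w\in L$ and $\lambda_u\not\equiv0$. It is $G$-stable, and it is finitely generated because $k(Y)$ is.

For $y\in Y$, let $D_y\subset T_y^*Y$ be spanned by the differentials of those ratios for which $\lambda_u(y)\ne0$. For general $y$ we have $\dim D_y=\operatorname{trdeg}_kF$. Since $G$ permutes the spaces $D_y$ transitively, this holds for every $y$.

An element $v\in\mathfrak m$ acts on $Q$ by a scalar $c(v)$. By (5), $(\tilde v\lambda_w)(e)=c(v)\lambda_w(e)$ for all $w\in L$. Hence
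$$D_e\text{ annihilates }\tilde v(e)\text{ for every }v\in\mathfrak m.\tag{6}$$
As $\mathfrak m$ has codimension one in $L$, we get $\operatorname{trdeg}_kF\le1$.

**Step 3. The group $G''$ acts trivially on $F$.**

We may assume that $F\neq k$. Then $F=k(C)$ for a smooth projective curve $C$, and $G$ acts on $C$. The rational map $\pi:Y\dashrightarrow C$ is equivariant, so it is regular by transitivity.

Choose points $c_i=\pi(y_i)$, $i=1,\dots,r$, with trivial common stabilizer in the algebraic group $\operatorname{Aut}(C)$. The corresponding orbit map embeds $\operatorname{Aut}(C)$ in $C^r$. For a family $(g_t)$ in $G$, each map $t\mapsto g_tc_i=\pi(g_ty_i)$ is a morphism. So the family induces a morphism to $\operatorname{Aut}(C)$.

The image of $G$ in $\operatorname{Aut}(C)$ is thus generated by irreducible constructible sets containing the identity. It is therefore a connected closed subgroup. It is not $\mathrm{PGL}_2$. So either it lies in a Borel subgroup of $\mathrm{PGL}_2$, or $C$ has positive genus and it is abelian. In both cases its second derived subgroup is trivial.

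**Step 4. Conclusion.**

Suppose that $G''$ is transitive on $X$. By (1), $L=L(G'')+L_x$, and so $L=L(G'')+\mathfrak m$. By Step 3, $\tilde v$ annihilates $F$ for every $v\in L(G'')$. Together with (6), this gives $D_e=0$, that is, $F=k$.

Fix $u\in L\setminus\mathfrak m$. Every $\lambda_w$ is now a constant multiple of $\lambda_u$. Evaluating at $e$ shows that $\lambda_w\equiv0$ for $w\in\mathfrak m$. Hence $Y_0=Y$ and $M=G$. So $G$ acts on the line $Q$, and $G'$ acts trivially on it.

Let $\gamma=(g_t)_{t\in P}$ be a family in $G'$. For $s\in P$ and $\tau\in T_sP$, let $\alpha_\gamma(\tau)\in Q$ be the class of the velocity of $(g_s^{-1}g_t)_t$ along $\tau$. If $\delta=(h_t)_{t\in P}$ is another family in $G'$, then
$$(g_sh_s)^{-1}g_th_t=\bigl(h_s^{-1}(g_s^{-1}g_t)h_s\bigr)\,(h_s^{-1}h_t).$$
Since $G'$ acts trivially on $Q$, the pointwise product $\gamma\delta$ satisfies $\alpha_{\gamma\delta}=\alpha_\gamma+\alpha_\delta$. Consequently $\alpha$ vanishes on every product of commutators of based families in $G'$.

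These products form a collection $\mathcal C$ as in Lemma 2.1 for the group $G''$. That lemma gives
$$T_x(G''x)\subset\mathfrak m(x)\ne T_xX,$$
contradicting the transitivity of $G''$. ∎

*Proof of Theorem D.* Suppose that $G$ does not involve $\mathrm{PGL}_2(k)$. The terms $G^{(j)}$ of its derived series are connected and do not involve it either.

Let $Z$ be an orbit of $G^{(2j)}$ of positive dimension. By Proposition 6.1, applied to the image of $G^{(2j)}$ in $\operatorname{Aut}(Z)$, the group $G^{(2j+2)}$ is not transitive on $Z$. Its orbits in $Z$ are permuted transitively by $G^{(2j)}$, so none is open. Hence all of them have dimension less than $\dim Z$.

By induction, all orbits of $G^{(2n)}$ have dimension zero. They are irreducible, so they are points, and $G^{(2n)}=\{1\}$. ∎

*Proof of Corollary D′.* Cantat, Kraft, Regeta and van Santen proved that, for quasi-affine $X$, a solvable subgroup of $\operatorname{Aut}(X)$ generated by one based family is a linear algebraic group [CKRS, Theorem A]. Our group $G$ is generated by the product of the given subgroups. So the first assertion follows from Theorem D.

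A connected solvable linear algebraic group generated by unipotent elements is unipotent, which gives the second assertion. Finally, by Knop's theorem a unipotent algebraic group is never 2-transitive on an orbit of positive dimension. So a group generated by finitely many $\mathbb G_a$-subgroups that is 2-transitive on a nontrivial orbit contains $F_2$. This is [AZ1, Conjecture 1]. ∎

## 7. Generic infinite transitivity

We prove Theorem E(3), working on the smooth locus of $X$ with $L=L(G)$. We use the characteristic zero case of the Borovik–Cherlin conjecture for algebraic groups, due to Freitag and Moosa [FM]. It states that a connected algebraic group that is transitive on a variety $Z$ of dimension $d\ge1$, and has an open orbit on $Z^{d+2}$, acts as $\mathrm{PGL}_{d+1}$ on $\mathbb P^d$. In particular, there is never an open orbit on $Z^{d+3}$.

The implication (a) ⇒ (b) is trivial.

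**(c) ⇒ (a).** Suppose that $L\to\bigoplus_{i\le m}T_{x_i}X$ is surjective. Its kernel has finite codimension, so it spans the tangent space at some further point $x_{m+1}$. Induction on $m$ and (1) give (a).

**(b) ⇒ (c).** Suppose that (c) fails, and put $K=k(X)$. Among the subspaces $V\subset L$ of finite codimension, choose one for which $E=K\cdot V$ has least dimension. Then $\dim_KE<n$.

For any other such subspace $V'$ we have $E=K\cdot(V\cap V')\subset K\cdot V'$. So $E$ is uniquely determined, and hence $G$-stable. Therefore $\mathfrak a=L\cap E$ is a $G$-stable ideal of finite codimension, and it spans no tangent space. For $x$ in the open orbit, $\mathfrak m=\mathfrak a+L_x$ is thus a proper subalgebra of $L$.

By Section 2, families in $G$ induce morphisms to $\mathrm{GL}(L/\mathfrak a)$. So the image of $G$ there is a connected algebraic group. Let $Z$ be the orbit of the point $z=\mathfrak m/\mathfrak a$ in the Grassmannian of $L/\mathfrak a$.

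For $g\in G$, the natural map $L\to T_{gz}Z$ is surjective by Lemma 2.1. Its kernel is the normalizer of $g_*\mathfrak m$, which contains $L_{gx}$. So this map factors through $T_{gx}X$. It follows that $\dim Z\le n$ and, by (b), that $G$ has an open orbit on $Z^{n+3}$. By the theorem of Freitag and Moosa, $Z$ is a point.

Thus $\mathfrak m$ is $G$-stable, and contains $L_{x'}$ for every $x'$ in the open orbit. But (b) gives $L_{x_1}+L_{x_2}=L$ for a general pair $(x_1,x_2)$. This contradicts $\mathfrak m\ne L$. ∎
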